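\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\tO}{\widetilde O}

\title{Finite-time blow-up for the reaction-diffusion system\\ of a single reversible reaction with mass-action kinetics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reaction-diffusion system of a single reversible mass-action reaction has been conjectured to possess global smooth solutions. We disprove this conjecture in three space dimensions. For an explicit reaction among four species, with suitable constant rate and diffusion coefficients, we construct smooth positive solutions that blow up in finite time. This happens in the whole space, on the torus, and in every smooth bounded domain with no-flux boundary conditions. The reaction satisfies detailed balance, dissipates the free energy and preserves the number of molecules. The singularity is self-similar and nonradial. Its profile is obtained by breaking the symmetry of a thin, converging reaction front. Diffusive mixing behind the corrugated front reverses the reaction in the mean, and this regenerates more reactant than the front consumes. Hence the regularity hypothesis in convergence estimates for structure-preserving schemes can fail under detailed balance, even for one reaction.
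\end{abstract}

\section{Introduction}

Reaction-diffusion systems with mass-action kinetics are basic models in chemistry, combustion and cell biology. We consider the case of one reversible reaction,
\[
\alpha_1X_1+\dots+\alpha_SX_S\ \rightleftharpoons\ \beta_1X_1+\dots+\beta_SX_S ,
\]
with nonnegative integers $\alpha_i,\beta_i$. The concentrations obey
\begin{equation}\label{RD}
\pp_tu_i=d_i\Delta u_i+(\beta_i-\alpha_i)\cR(u),\qquad \cR(u)=k^+u^\alpha-k^-u^\beta ,
\end{equation}
with periodic or homogeneous Neumann boundary conditions. Here $d_i$ and $k^\pm$ are positive constants, and $u^\alpha=\prod_iu_i^{\alpha_i}$.

Such a system always satisfies detailed balance, that is, $\cR(u^\infty)=0$ for some positive vector $u^\infty$. In terms of the reaction trajectory $R=\int_0^t\cR(u)\dd t'$, smooth positive solutions satisfy the energy-dissipation law \cite{WLLE}
\begin{equation}\label{ED}
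\frac{\mathrm d}{\mathrm dt}\int_\Omega\sum_iu_i\Big(\ln\frac{u_i}{u_i^\infty}-1\Big)\dd x
=-\int_\Omega\Big[\sum_id_i\frac{|\nabla u_i|^2}{u_i}+\pp_tR\,\ln\Big(1+\frac{\pp_tR}{k^-u^\beta}\Big)\Big]\dd x\le0 .
\end{equation}
Liu, Wang and Wang \cite{LWW} used this law to design a positivity-preserving, energy stable splitting scheme. Liu, Wang, Wang and Wise \cite{LWWW} proved its convergence in the maximum norm for $A+B\rightleftharpoons C$, and indicated that the analysis extends to other systems with detailed balance. Their estimate assumes a smooth exact solution on the whole time interval. It is therefore natural to ask whether \eqref{RD} always has one.

Global classical solutions are known for quadratic reactions \cite{Kanel,CGV,Souplet,FMT}, for cubic reactions in one dimension \cite{STY}, for nearly equal diffusion coefficients \cite{CDF}, and for special stoichiometries \cite{Laamri}. For reactions of arbitrary order, Fischer constructed global renormalized solutions \cite{F15} and proved weak-strong uniqueness \cite{F17}. The introduction of \cite{F17} records the conjecture that smooth solutions of \eqref{RD} exist globally for every single reversible reaction.

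\begin{remark}
The closest negative results are those of Pierre and Schmitt \cite{PS97,PS23}, who showed that positivity and control of mass do not prevent blow-up. We follow them in looking for a self-similar singularity. Their nonlinearities are designed to fit a prescribed solution and do not come from reversible reactions. For chemical systems, the question is described as a major open problem in the recent work \cite{AKT}. Global existence for a class of reversible reactions of arbitrary order is asserted in the preprint \cite{Kouachi}. By our result, no statement of that kind can cover all systems \eqref{RD}.
\end{remark}

In this paper we show that the conjecture is false. For every sufficiently large integer $N$, the reaction
\begin{equation}\label{reaction}
2X_1+X_2+NX_3+3X_4\ \rightleftharpoons\ 3X_1+2X_2+(N+1)X_3
\end{equation}
admits constants $d_i,k^\pm$ and smooth positive data in dimension three for which all four concentrations blow up like $(T-t)^{-1/(N+5)}$. The precise statement is Theorem~\ref{main}.

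The main difficulty is that \eqref{RD} contains no function that could be adjusted to a given solution. Moreover, the same scalar source $\cR(u)$ has to make the products and the reactant grow together. The mechanism is as follows. The products $X_1,X_2$ diffuse slowly and form a thin front that converges to a point. The product $X_3$ accelerates this front at the self-similar rate. A small corrugation of the front leaves behind an angular pattern in $u_2-u_1$. As diffusion flattens the pattern, the product $u_1u_2$ rises above its equilibrium value in the mean, and the reaction runs backwards. This effect is weak, but it decays only like $|x|^{-2}$. In three dimensions it therefore outweighs the front on large scales, which are the scales seen by the rapidly diffusing reactant $X_4$.

Section~\ref{sec2} introduces the self-similar formulation and the linear estimates. The main theorem is stated in Section~\ref{sec3}, where the profile is constructed. Bounded domains are treated in Section~\ref{sec4}, and Section~\ref{sec5} contains concluding remarks.

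\section{The self-similar formulation and linear estimates}\label{sec2}

For the reaction \eqref{reaction} we have
\[
\beta-\alpha=(1,1,1,-3),\qquad \cR(u)=u_1^2u_2u_3^N\,(k^+u_4^3-k^-u_1u_2u_3).
\]
We set
\begin{equation}\label{param}
\begin{gathered}
a=\frac1{N+5},\qquad \e=(\ln N)^{-2},\qquad \eta=\exp(-\e^{-1/4}),\\
d_1=\e,\qquad d_2=(1+\eta^2)\e,\qquad d_3=D\in[\tfrac12,1],\qquad d_4=\eta^{-16}.
\end{gathered}
\end{equation}
The numbers $D$ and $k^\pm$ are chosen later, and $N$ is always large. For all fixed $c,k>0$,
\[
e^{-c/\e}\ll a^k,\qquad a\ll\eta^k,\qquad e^{-c/\sqrt\e}\ll\eta^k,\qquad \eta\ll\e^k .
\]
In Sections~\ref{sec2} and~\ref{sec3}, the positive constants $c,C$ and those in $O(\cdot)$ and $\asymp$ are independent of $N$ and $D$. We write
\[
X\lesssim Y\quad\text{or}\quad X=\tO(Y)\qquad\text{if}\qquad |X|\le C\e^{-C}Y .
\]
Thus $\lesssim$ allows a polynomial loss in $\e$. A quantity of size $O(e^{-c/\e})$ is called exponentially small.

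For $y\in\R^3$ let $r=|y|$, $b=(1+r^2)^{-1}$ and $h=\ln(1+r^2)$. Define
\[
L_d=\tfrac12y\cdot\nabla-d\Delta,\qquad j_d=1-L_dh=b+d(6+2r^2)b^2,\qquad
E_d=j_d+2dh'\pp_r-ad(h')^2 .
\]
Since $\cR$ is homogeneous of degree $1+1/a$, the function
\begin{equation}\label{ansatz}
u(x,t)=(T-t+|x|^2)^{-a}\,U\Big(\frac{x}{\sqrt{T-t}}\Big)
\end{equation}
solves \eqref{RD} if and only if
\begin{equation}\label{profile}
\e(L_{d_i}+aE_{d_i})U_i=(\beta_i-\alpha_i)\rho,\qquad \rho=\e\, b\,\cR(U).
\end{equation}
We take the scalar function $\rho$ as the unknown.

We work with functions $u=\sum_{l\ \mathrm{even}}u_l(r)\cP_l$, where $\cP_l$ is the Legendre polynomial of degree $l$ in $y_3/r$. The spherical mean is $\bar u=u_0$. For a positive radial weight $m$, let
\[
\|u\|_m=\sum_le^{\e l}\,\|u_l/m\|_{L^\infty}.
\]
The product $\cP_l\cP_k$ is a convex combination of the $\cP_j$ with $j\le l+k$. Hence $\|uv\|_{mm'}\le\|u\|_m\|v\|_{m'}$. In particular, the weight $1$ gives a Banach algebra norm $\|\cdot\|_1$ that dominates the supremum norm. The front will lie at $r=1$. Its stretched variable and its weight are
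\[
z=\frac{r^2-1}{2\e},\qquad \varpi=e^{-|z|/4}+\e^3\mathbf 1_{\{r>1\}} .
\]

On the mode $l$, with $\Lambda=l(l+1)$, the operator $L_d$ acts as
\[
L_{d,\Lambda}=-\frac d{\omega_d}\pp_r(\omega_d\pp_r)+\frac{d\Lambda}{r^2}.
\]
Here $\omega_d$ is the probability density on $(0,\infty)$ proportional to $r^2e^{-r^2/4d}$. We write $\langle g\rangle_d=\int_0^\infty\bar g\,\omega_d\dd r$, so that $\langle j_d\rangle_d=1$.

We use the maximum principle for bounded solutions throughout. The ends $r=0$ and $r=\infty$ are handled as usual, with small multiples of $1/r$ and $\ln r$. For $\Lambda>0$, comparison with constants shows that the bounded solution on $(0,\infty)$ satisfies
\begin{equation}\label{MP}
\sup|L_{d,\Lambda}^{-1}g|\le(d\Lambda)^{-1}\sup r^2|g| .
\end{equation}
If $u$ is bounded near infinity and $L_{d,0}u=g$, then
\begin{equation}\label{flux}
u'(r)=\frac1{d\,\omega_d(r)}\int_r^\infty g\,\omega_d,\qquad\text{and}\qquad
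|u'(r)|\le\frac3r\sup_{[r,\infty)}|g|\quad\text{if }r^2\ge16d .
\end{equation}

\begin{lem}\label{lemS}
Let $\e\le d\le\eta^{-16}$, $\hat d=d+1/d$ and $\|s\|_*=\|s\|_1+\|r\pp_rs\|_b$. The bounded solution $s=S_dg$ of
\[
L_ds=g-\langle g\rangle_d\,j_d,\qquad \bar s(1)=0,
\]
satisfies $\|S_dg\|_*\le C\hat d^C\|g\|_b$. The equation $(L_d+aE_d)U=g$ has a solution $U=M/a+s$, with $M\in\R$ and $\bar s(1)=0$, such that
\[
|M-\langle g\rangle_d|+\|s-S_dg\|_*\le Ca\hat d^C\|g\|_b .
\]
These solution operators are linear, act mode by mode, and are norm continuous in $d$.
\end{lem}

\begin{proof}
For $l=0$ the right-hand side has zero mean, so $\int_r^\infty=-\int_0^r$ in \eqref{flux}. We use the latter form for $r^2\le16d$ and the bound in \eqref{flux} otherwise. This gives $|s'|\le C\hat d^C(1+r)^{-3}\|g\|_b$.

For $l\ge2$, \eqref{MP} bounds $\Lambda s_l$. Then \eqref{flux} bounds $r^3s_l'$ for $r^2\ge16d$. In the variable $t=\ln r$ the equation reads
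\[
\pp_t^2s_l+(1-r^2/2d)\pp_ts_l=\Lambda s_l-r^2g_l/d ,
\]
which bounds $rs_l'$ for $r^2\le16d$. All constants are independent of $l$.

The equation for $U$ is $L_ds+Mj_d=g-aE_ds+aMd(h')^2$, and it is solved by a Neumann series. Continuity in $d$ follows from $L_{d'}=(d'/d)L_d+\frac12(1-d'/d)r\pp_r$.
\end{proof}

For $i=1,2$, let $\cU_ig$ be the solution of $\e(L_{d_i}+aE_{d_i})U=g$ given by Lemma~\ref{lemS}. We compare it with the bounded solution $p=\cT g$ of the Dirichlet problem
\[
\e L_\e p=g\quad(r>\tfrac12),\qquad p=0\quad(r\le\tfrac12).
\]

\begin{lem}\label{lemT}
If $\|g\|_{b\varpi}\le1$ and $i=1,2$, then
\[
\|\cT g\|_\varpi\lesssim1,\qquad \|\cU_ig\|_{\sqrt\varpi}\lesssim1,\qquad \|\cU_ig-\cT g\|_1\lesssim\eta^2 .
\]
Moreover, $L_\e(\cU_ig-\cT g)\lesssim\eta^2b$ for $r>\frac12$.
\end{lem}

\begin{proof}
Let $B=e^{z/4}$ for $r\le1$, and $B=1+(1-r^{-2})/(8\e)$ for $r\ge1$. This function is $C^1$ and increasing, and $B\lesssim\varpi$. For $d\in\{d_1,d_2\}$,
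\begin{equation}\label{barrier}
L_dB\ge\Big(\frac{r^2}{32\e}-2\Big)B\quad(r<1),\qquad L_dB\ge\frac1{8\e r^2}\quad(r>1).
\end{equation}
Thus $L_dB\ge b\varpi$ for $r\ge\frac12$, which gives the first estimate mode by mode. We also have $L_dB\ge b\varpi-C\varpi(0)b$ everywhere, $E_dB\ge0$ and $E_d1\ge b/2$. Therefore
\begin{equation}\label{barrier2}
\widetilde B=B+C\varpi(0)/a\qquad\text{satisfies}\qquad (L_d+aE_d)\widetilde B\ge b\varpi .
\end{equation}
Since $\varpi(0)=\min\varpi$ is exponentially small, $\widetilde B\lesssim\sqrt\varpi$. This is the second estimate.

Let $U=\cU_ig$. By Lemma~\ref{lemS} and the bound just proved, $r\pp_rU$ and $E_{d_i}U$ are $\tO(1)$ in the norm $\|\cdot\|_b$. By the equation, so is $\Delta U$. For $r>\frac12$ it follows that
\[
L_\e(U-\cT g)=(d_i-\e)\Delta U-aE_{d_i}U
\]
is $\tO(\eta^2)$ in that norm. For $r\le\frac12$, the function $U-\cT g=U$ is exponentially small. We conclude by comparing each mode with a multiple of $5-r^{-2}$.
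\end{proof}

For the region outside the front we use the notation
\[
|u|_R=\sup_{r>R}|u|,\qquad [u]_R=\sup_{r>R}\big(r|\nabla u|+r^2|\Delta u|\big).
\]

\begin{lem}\label{lemE}
Let $\|u\|_1\lesssim1$.
\begin{enumerate}
\item[(i)] If $R\ge\frac12$ and $d\in\{d_1,d_2\}$, then $[u]_R\lesssim|u-\bar u|_R+|r^2L_du|_R+e^{-c/\e}$.
\item[(ii)] Let $1\le R\le10$, and let $q\ge c/(\e r^2)$ for $r>R$. If $(L_\e+q)u\le0$ there, then $u\le e^{-c'/\e}$ for $r\ge R+1$. In general, $|u|_{R+1}\lesssim|r^2(L_\e+q)u|_R+e^{-c'/\e}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $2\le l\le\e^{-2}$ we use $|u_l|_R\le(2l+1)|u-\bar u|_R$. For larger $l$ we use the factor $e^{\e l}$ in the norm. This bounds the angular gradient and the angular Laplacian. Now apply \eqref{flux} along each ray to bound $r^3\pp_ru$, and use $d\Delta u=\frac12r\pp_ru-L_du$.

(ii) For small $c''>0$, the function $\exp(c''(r^{-2}-R^{-2})/\e)$ is a supersolution. This proves the first claim. For the second, subtract a suitable constant from $\pm u$.
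\end{proof}

\section{Blow-up analysis and construction of the profile}\label{sec3}

Our main result is the following.

\begin{thm}\label{main}
For every sufficiently large integer $N$ there are positive constants $d_1,\dots,d_4$ and $k^\pm$ such that the system \eqref{RD} of the reaction \eqref{reaction} has the following properties, with $a=1/(N+5)$.
\begin{enumerate}
\item[(i)] There is a smooth map $U:\R^3\to(0,\infty)^4$, with components bounded above and bounded away from zero, such that \eqref{ansatz} is a solution in $\R^3\times(-\infty,T)$.
\item[(ii)] Let $\Omega$ be a flat three-dimensional torus, or a smooth bounded domain in $\R^3$ with homogeneous Neumann conditions. Let $x_0\in\Omega$. For every sufficiently small $T>0$ there are smooth, strictly positive initial data, constant outside a small ball, whose classical solution exists on $[0,T)$ and satisfies
\[
(T-t)^a\,u\big(x_0+y\sqrt{T-t},\,t\big)\to(1+|y|^2)^{-a}U(y)\qquad\text{as }t\uparrow T,
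\]
locally uniformly in $y$. The solution stays bounded outside every neighborhood of $x_0$.
\end{enumerate}
In particular, every component blows up at time $T$.
\end{thm}

This section proves (i). We first solve a scalar model problem and find a value of $D$ at which its radial solution loses symmetry. We then perturb to the full problem and determine the sign of $\rho$ far from the front.

\subsection{A radial front for the model problem}

Let $f(P)=P^3(1-P^2)$. The model problem, for a function $\rho$ and a constant $\kappa$, is
\begin{equation}\label{model}
\rho=\cG_0(\rho,\kappa):=\kappa\,\cK[\rho]\,f(\cT\rho),\qquad
\cK[\rho]=2b\,\exp\big(S_D\rho/\langle\rho\rangle_D\big).
\end{equation}
It results formally from \eqref{profile} when $a\to0$ and $d_2\to d_1$. With $\nu=\e^2\Lambda$ we have
\[
A_\nu:=\e L_{\e,\Lambda}=r^2\big(-\pp_z^2+\tfrac12\pp_z\big)-3\e\pp_z+\nu r^{-2}.
\]
The limiting front is $\Phi(z)=(1+e^{-z})^{-1/2}$. It satisfies $\Phi'=\frac12\Phi(1-\Phi^2)$, and
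\[
\varphi:=-\Phi''+\tfrac12\Phi'=\tfrac34f(\Phi),\qquad \int_\R\varphi\dd z=\tfrac12 .
\]
The operator $\mathcal M=-\pp_z^2+\frac12\pp_z-\frac34f'(\Phi)$ annihilates $\Phi'$.

Let $\cD$ be the space of functions $p(r)$ on $[\frac12,\infty)$ with $p(\frac12)=0$ and
\[
\|p\|_\cD=\|p\|_\varpi+\|A_0p\|_{b\varpi}<\infty .
\]
We extend $p$ and $A_\nu p$ by zero to $r<\frac12$. Local ODE estimates give $|\pp_zp|\le C\varpi\|p\|_\cD$ for $\frac12\le r\le10$.

\begin{lem}\label{pinned}
Fix $C_0$ and $\nu_0$. Suppose that radial functions $K,P$ satisfy
\begin{equation}\label{hyp}
C_0^{-1}b\le K\le C_0b,\qquad |K-\tfrac34|\le C_0(\e+|r-1|),\qquad |P-\Phi|\le C_0\e\varpi .
\end{equation}
For small $\e$ and $0\le\nu\le\nu_0$, the problem
\[
\big(A_\nu-Kf'(P)\big)p=g+\xi Kf(P)\quad(r>\tfrac12),\qquad p|_{r=1}=t,
\]
has a unique solution $(p,\xi)\in\cD\times\R$, and $\|p\|_\cD+|\xi|\le C(\|g\|_{b\varpi}+|t|)$.
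\end{lem}

\begin{proof}
Define $\Psi=\Phi'\psi$ by $\psi(0)=1$ and
\[
\psi'(z)=\frac{e^{z/2}}{\Phi'(z)^2}\int_z^{\pm\infty}e^{-|s|/4-s/2}\,\Phi'(s)\dd s\qquad\text{for }\pm z>0 .
\]
Then $\mathcal M\Psi=e^{-|z|/4}$ for $z\ne0$. We have $\Phi'\asymp e^{z/2}$ on the left and $\Phi'\asymp e^{-z}$ on the right. It follows that $\Psi\asymp e^{-|z|/4}$ and $|\Psi'|\le C\Psi$. With $V=Kf'(P)$,
\[
(A_0-V)\Psi=r^2e^{-|z|/4}+\big(\tfrac34r^2f'(\Phi)-V\big)\Psi-3\e\Psi' .
\]
The bracket is $O(\sqrt\e)$ for $r\le1+\sqrt\e$. For larger $r$, the whole right-hand side is $o(\e^3b)$. Also $V\le-cb$ when $z$ exceeds a fixed constant. Hence
\[
(A_\nu-V)\big(\Psi+\e^3\mathbf 1_{\{r>1\}}\big)\ge c\,b\varpi
\]
on each of the intervals $(\frac12,1)$ and $(1,\infty)$. For given $\xi$, the two Dirichlet problems are therefore uniquely solvable, with $|p|\le C\varpi(\|g\|_{b\varpi}+|t|+|\xi|)$.

It remains to choose $\xi$ so that $\pp_zp$ has no jump at $r=1$. The jump is affine in $\xi$, and its value at $\xi=0$ is $O(\|g\|_{b\varpi}+|t|)$. The solution with source $\varphi$ and $t=0$ is nonnegative. By comparison, it is at least $c|z|(1-|z|)$ for $|z|\le1$, so its jump is at least $2c$. Since $\|Kf(P)-\varphi\|_{b\varpi}=O(\e)$, the coefficient of $\xi$ in the jump is at least $c$.
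\end{proof}

If $g$ is radial and $\|g\|_{b\varpi}\le1$, then $\int|g|\dd r\le C\e$. Thus $|\langle g\rangle_D|\le C\e$, and \eqref{flux} gives $|(S_Dg)'|\le C\e(1+r)^{-3}$. Moreover, $\langle\varphi\rangle_D=\e\,\omega_D(1)(\frac12+O(\e))$. For radial $\rho,\sigma$ with $\|\rho-\varphi\|_{b\varpi}$ small, it follows that
\begin{equation}\label{Kest}
\Big|\ln\frac{\cK[\rho]}{2b}\Big|\le C\min(|r-1|,1),\qquad
\big|(\ln\cK)'[\rho]\,\sigma\big|\le C\min(|r-1|,1)\,\|\sigma\|_{b\varpi}.
\end{equation}
Under \eqref{hyp} we have $\min(|r-1|,1)\,|f(P)|\le C\e\varpi$. Radial variations of $\cK$ therefore contribute only $O(\e)$ to the derivative of $\cG_0$.

\begin{prop}\label{radial}
Problem \eqref{model} has a radial solution $(\rho_*,\kappa_*)$ that depends continuously on $D\in[\frac12,1]$. The functions $P_*=\cT\rho_*$ and $K_*=\kappa_*\cK[\rho_*]$ satisfy \eqref{hyp}, and $\|\rho_*-\varphi\|_{b\varpi}\le C\e$.
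\end{prop}

\begin{proof}
Let $P_0=\chi(r)\Phi(z)$, where $\chi$ is a fixed smooth cutoff that vanishes for $r\le\frac12$ and equals $1$ for $r\ge\frac34$. Then $\|A_0P_0-\varphi\|_{b\varpi}\le C\e$. By \eqref{Kest}, the functions $P_0$ and $K_0=\frac34\cK[A_0P_0]$ satisfy \eqref{hyp}.

We seek $\rho=A_0(P_0+p)$ and $\kappa=\frac34(1+\xi)$, with $p|_{r=1}=0$. The equation becomes
\[
\big(A_0-K_0f'(P_0)\big)p-\xi K_0f(P_0)=\cG_0(\rho,\kappa)-A_0P_0-K_0f'(P_0)p-\xi K_0f(P_0).
\]
At $(p,\xi)=0$, the right-hand side is $O(\e)$ in $\|\cdot\|_{b\varpi}$. On a ball of radius $C_1\e$ in $\cD\times\R$, its Lipschitz constant is at most $C(C_1)\e$, by \eqref{Kest}. Lemma~\ref{pinned} and the contraction principle complete the proof.
\end{proof}

\subsection{Linear analysis and loss of radial symmetry}

Put $V_*=K_*f'(P_*)$, $W=\ln K_*$ and $\omega=\omega_D$, and let
\[
m=\langle\rho_*\rangle_D/\e=\tfrac12\omega(1)+O(\e),\qquad v=\frac1{2D}\in[\tfrac12,1],\qquad \vartheta=\int_0^1\omega\dd r .
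\]
Let $\cL=I-\pp_\rho\cG_0(\rho_*,\kappa_*)$. On a mode $l\ge2$ it acts as
\[
\cL\sigma=\sigma-V_*\cT\sigma-\rho_*w_\Lambda[\sigma],\qquad w_\Lambda[\sigma]=(\e m)^{-1}L_{D,\Lambda}^{-1}\sigma .
\]
It is convenient to allow all real $\Lambda\ge6$. We write $\lambda=\e\Lambda$ and, as before, $\nu=\e^2\Lambda$.

For large $\nu$, the supersolution $e^{-|z|/4}+\e^3\min(1,e^{z/4})$ of $A_\nu$ gives $\|\cT\sigma\|_\varpi\le C\nu^{-1}\|\sigma\|_{b\varpi}$. By \eqref{MP}, $|w_\Lambda[\sigma]|\le C\e\nu^{-1}\|\sigma\|_{b\varpi}$. We may thus fix $\nu_0$ so that $\|\cL-I\|\le\frac12$ on all modes with $\nu\ge\nu_0$. From now on, $\nu\le\nu_0$.

Let $g_-$ and $g_+$ be the positive solutions of $L_{D,\Lambda}g=0$ that are bounded at $0$ and at $\infty$, respectively, with $g_\pm(1)=1$. The first is increasing and the second is decreasing. Put $\gamma_-=g_-'(1)$ and $\gamma_+=-g_+'(1)$. Locally uniformly in $r>0$,
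\begin{equation}\label{logder}
\mp\frac{r\,g_\pm'(r)}{\sqrt\Lambda\,g_\pm(r)}\to1\qquad\text{as }\Lambda\to\infty .
\end{equation}
Indeed, rescale by $r/\sqrt\Lambda$ around a point $r$ and normalize. By Harnack's inequality, we obtain in the limit a positive monotone solution of $g''=g$ on $\R$, and this is an exponential.

The kernel of $L_{D,\Lambda}^{-1}$ is
\[
\Gamma(r,s)=\frac{g_-(\min(r,s))\,g_+(\max(r,s))\,\omega(s)}{D\,\omega(1)(\gamma_-+\gamma_+)} .
\]
For $s\in[\frac12,2]$ and all $r$, it satisfies $\Gamma(r,s)\le\Gamma(s,s)\le C\Lambda^{-1/2}$ and $|\pp_s\Gamma|\le C$.

Let $p\in\cD$ and $w=w_\Lambda[A_\nu p]$, so that $mw=\int_{1/2}^\infty\Gamma\,L_{\e,\Lambda}p\dd s$. By \eqref{MP}, the part $s\ge2$ contributes $O(\e^2\|p\|_\cD)$. On $[\frac12,2]$ we integrate by parts once and pass to the variable $z=z(s)$. This gives
\begin{equation}\label{wform}
\frac{m\,w(r)}\e=\int_{\{1/2<s<2\}}\Big[\pp_s\Gamma\,\big(\pp_zp-\tfrac12p\big)-\frac{\Gamma p}{2s}+\frac{\e\Lambda\Gamma p}{s^3}\Big]\dd z+O(\e\|p\|_\cD).
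\end{equation}
Since $\e\Lambda\Gamma\le C\sqrt\nu$, we obtain
\begin{equation}\label{wbound}
\sup\big|w_\Lambda[A_\nu p]\big|\le C\e\|p\|_\cD .
\end{equation}
Consequently, Lemma~\ref{pinned} remains true for the problem
\begin{equation}\label{pinned2}
(A_\nu-V_*)p-\rho_*w_\Lambda[A_\nu p]=g+\xi\rho_*,\qquad p|_{r=1}=t .
\end{equation}
Let $(p_\Lambda,\xi_\Lambda)$ be its solution for $g=0$ and $t=\Phi'(0)$. The number $\xi_\Lambda$ decides whether $\cL$ is invertible on the mode.

\begin{lem}\label{disp}
Consider a sequence of parameters with $\e\to0$ and $\nu\to\nu_\infty\in[0,\nu_0]$. If $\nu_\infty>0$, then $\liminf|\xi_\Lambda|>0$. If $\nu_\infty=0$, then $p_\Lambda\to\Phi'$ in $C^1_{\rm loc}$ with respect to $z$, and
\begin{equation}\label{dispersion}
\frac{\xi_\Lambda}\e=4\lambda-2\mu_\Lambda+o(1+\lambda),\qquad
\mu_\Lambda=1+\frac{v(\theta_\Lambda-\vartheta)}{\omega(1)},\qquad
\theta_\Lambda=\frac{\gamma_++v-3}{\gamma_-+\gamma_+}.
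\end{equation}
Moreover, $\frac25\le\mu_\Lambda\le C$, and $\theta_\Lambda\to\frac12$ as $\Lambda\to\infty$.
\end{lem}

\begin{proof}
Along a subsequence, $(p_\Lambda,\xi_\Lambda)$ converges to a solution of $(\mathcal M+\nu_\infty)p=\xi\varphi$ on $\R$, with $p(0)=\Phi'(0)$ and $|p|\le Ce^{-|z|/4}$.

Suppose that $\nu_\infty>0$ and $\xi=0$. Then $p$ decays faster than $\Phi'$ at both ends. The maximum principle for $p/\Phi'$ gives $p=0$, a contradiction. If $\nu_\infty=0$, testing with $\Phi'e^{-z/2}$ gives $\xi=0$, and hence $p=\Phi'$.

To prove \eqref{dispersion}, let $\zeta=\e\pp_rP_*$, which tends to $\Phi'$ locally in $z$. Differentiating $A_0P_*=K_*f(P_*)$ yields
\[
(A_0-V_*)\zeta=\e W'\rho_*-\e\big(\tfrac12+2\e r^{-2}\big)\zeta .
\]
The operator $A_\nu$ is symmetric for the measure $\mathrm d\mathfrak m=r^2e^{-z/2}\dd r/\e$. We test \eqref{pinned2} with $\zeta$ on $r>\frac12$. Writing $w=w_\Lambda[A_\nu p_\Lambda]$, we get
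\begin{equation}\label{test}
\frac{\xi_\Lambda}\e\int\rho_*\zeta\dd\mathfrak m
=\int\Big(\frac{\lambda-2\e}{r^2}-\frac12\Big)p_\Lambda\zeta\dd\mathfrak m
+\int\Big(W'p_\Lambda-\frac w\e\zeta\Big)\rho_*\dd\mathfrak m+O(e^{-c/\e}).
\end{equation}
Here we used that $|\rho_*|\le Ce^{3z/4}$ for $z\le0$, so that \eqref{flux} gives $|\zeta|r^2e^{-z/2}\le C\min(1,e^{-z/2})$. This makes the boundary term at $r=\frac12$ exponentially small. Together with $|W'|\le C$ and \eqref{wbound}, these bounds also justify dominated convergence in \eqref{test}.

Fix $x\in\R$ and let $z(r)=x$. Put $\Gamma_0=2v/(\gamma_-+\gamma_+)$. Since $\e\sqrt\Lambda\to0$, for fixed $z=z(s)\ne x$ we have
\[
\Gamma=\Gamma_0+o(1),\qquad \pp_s\Gamma=\Gamma_0(2-v-\gamma_+)+2v\mathbf 1_{\{z<x\}}+o(1).
\]
Therefore \eqref{wform} gives
\[
mw(r)/\e=v\theta_\Lambda-2v\int_{-\infty}^x\varphi\dd z+o(1).
\]
On the other hand, $L_DW=\rho_*/(\e m)-1$, so that
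\[
mW'(r)=\frac{2v}{\omega(r)}\int_0^r\Big(m-\frac{\rho_*}\e\Big)\omega=v\vartheta-2v\int_{-\infty}^x\varphi\dd z+o(1).
\]
Thus $W'-w/\e=2-2\mu_\Lambda+o(1)$ for each fixed $x$. An integration by parts shows that $\int(\Phi')^2e^{-z/2}\dd z=4\int\varphi\,\Phi'e^{-z/2}\dd z$. Now \eqref{dispersion} follows from \eqref{test}.

The limit of $\theta_\Lambda$ and the upper bound for $\mu_\Lambda$ follow from \eqref{logder}. For the lower bound, note that $G=r^{-3}e^{vr^2/2}$ solves $L_{D,6}G=0$. The function $\omega(G'g_+-Gg_+')$ has derivative $(6-\Lambda)\omega Gg_+/r^2\le0$, and it is positive for large $r$. It is therefore positive at $r=1$, which means that $\theta_\Lambda>0$. Finally,
\[
\frac{v\vartheta}{\omega(1)}=v\int_0^1r^2e^{v(1-r^2)/2}\dd r\le\frac{\sqrt e}3<\frac35 .\qedhere
\]
\end{proof}

\begin{prop}\label{linear}
For small $\e$ there are an even integer $l_*\asymp\e^{-1/2}$ and a compact interval $J\subset[\frac12,1]$ with the following properties, where $\Lambda_*=l_*(l_*+1)$.
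\begin{enumerate}
\item[(i)] At the two endpoints of $J$, the number $\xi_{\Lambda_*}$ has opposite signs and modulus at least $c\e^{3/2}$.
\item[(ii)] For $D\in J$, the problem
\[
\cL\sigma-\xi_0\rho_*-\xi_1\rho_*\cP_{l_*}=g,\qquad (\cT\sigma)_0(1)=(\cT\sigma)_{l_*}(1)=0,
\]
has a unique solution, and $\|\sigma\|_{b\varpi}+|\xi_0|+|\xi_1|\lesssim\|g\|_{b\varpi}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let
\[
\lambda_\infty(D)=\frac12\Big(1+\frac{v(\frac12-\vartheta)}{\omega(1)}\Big)\ge\frac15 .
\]
This expression is analytic in $D>0$ and tends to infinity with $D$. Hence it is not constant on $[\frac12,1]$. Let $I=[\frac1{20},\,1+\max_{[1/2,1]}\lambda_\infty]$. By Lemma~\ref{disp}, $|\xi_\Lambda|\ge c\e$ if $\lambda\notin I$, and $\xi_\Lambda/\e\to4(\lambda-\lambda_\infty(D))$ uniformly in $\lambda\in I$ and $D$.

We claim that the $\lambda$-derivative converges as well. For fixed $p\in\cD$, the function $w=w_\Lambda[A_\nu p]$ satisfies
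\[
L_{D,\Lambda}\pp_\Lambda w=(\e p/m-Dw)r^{-2},\qquad L_{D,\Lambda}\pp_\Lambda^2w=-2Dr^{-2}\pp_\Lambda w .
\]
By \eqref{MP} and \eqref{wbound}, $\Lambda|\pp_\Lambda w|+\Lambda^2|\pp_\Lambda^2w|\le C\e\|p\|_\cD$. Also $\pp_\lambda A_\nu=\e r^{-2}$. So the first two $\lambda$-derivatives of the operator in \eqref{pinned2} are $O(\e)$ on $I$, and therefore $|\pp_\lambda^2\xi_\Lambda|\le C\e$. By interpolation, $\pp_\lambda\xi_\Lambda/\e\to4$ uniformly.

Thus $\xi_\Lambda$ has exactly one zero $\lambda_\e(D)$ in $I$. It is continuous in $D$ and tends uniformly to $\lambda_\infty(D)$. Define $\ell(D)>0$ by $\e\ell(\ell+1)=\lambda_\e(D)$. The length of the range of $\ell$ tends to infinity. We can therefore choose an even $l_*$ and an interval $J$ such that $|\ell-l_*|\le\frac12$ on $J$, and $\ell-l_*$ takes the values $\frac12$ and $-\frac12$ at its two ends. This proves (i). It also shows that $|\xi_\Lambda|\ge c\e^{3/2}$ on $J$ for all other even $l\ge2$ with $\nu\le\nu_0$.

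We prove (ii) mode by mode. The modes with $\nu\ge\nu_0$ were treated above. For the others, write $\sigma=g\mathbf 1_{\{r<1/2\}}+A_\nu p$. The first term only adds a source of norm $\tO(\|g\|_{b\varpi})$ to the equation for $p$. For $l=0$ we use Lemma~\ref{pinned} and \eqref{Kest}. For $l=l_*$ we use \eqref{pinned2} with $t=0$. For any other $l$ we solve \eqref{pinned2} and subtract $(\xi/\xi_\Lambda)p_\Lambda$. The bounds are uniform in $l$, so they can be summed.
\end{proof}

\begin{remark}
Resonance and symmetry breaking in high angular modes are known features of thin layers in elliptic problems \cite{AMN,MMW,Miyamoto}. The reduction of a layer coupled to a smooth field to a scalar relation like \eqref{dispersion} is in the spirit of \cite{NF,HS}. We borrow these ideas, but use no result from those papers.
\end{remark}

\subsection{A nonradial solution of the full equation}

Given $\rho$ near $\rho_*$, put $U_1=\cU_1\rho$ and $U_2=\cU_2\rho$. For $i=3,4$, let $(M_i,s_i)$ be given by Lemma~\ref{lemS} with $d=d_i$ and $g=\rho$. We shall need $M_4<0$, which is not yet known. For the moment we replace $M_4$ by $\widehat M_4=\min(M_4,-\eta^{24})$. Define
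\begin{equation}\label{full}
\begin{gathered}
K=2\kappa b\,(1+as_3/M_3)^{N+1}\,U_1^2U_2,\qquad
\Theta=\frac{(1+as_4/\widehat M_4)^3}{1+as_3/M_3},\\
\cG(\rho,\kappa)=K\,(\Theta-U_1U_2).
\end{gathered}
\end{equation}
We abbreviate $p_*=p_{\Lambda_*}$, $\sigma_*=A_{\e^2\Lambda_*}p_*$ and $w_*=w_{\Lambda_*}[\sigma_*]$.

\begin{prop}\label{nonradial}
For some $D\in J$, the equation $\rho=\cG(\rho,\kappa)$ has a solution with
\begin{equation}\label{expansion}
\rho=\rho_*+\eta\,\sigma_*\cP_{l_*}+\sigma,\qquad \|\sigma\|_{b\varpi}+|\kappa-\kappa_*|\lesssim\eta^2 .
\end{equation}
\end{prop}

\begin{proof}
Consider the ball $\|\rho-\rho_*\|_{b\varpi}+|\kappa-\kappa_*|\le\sqrt\eta$. There $\cG_0$ is smooth, with second derivative $\tO(1)$. By Lemma~\ref{lemS} and the identity $a(N+1)=1-4a$,
\begin{equation}\label{small}
\|\Theta-1\|_1+\big\|(1+as_3/M_3)^{N+1}-\exp(S_D\rho/\langle\rho\rangle_D)\big\|_1\le\sqrt a .
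\end{equation}
The same bound holds for the Lipschitz constants of these two expressions.

With $P=\cT\rho$, expand $U_1^2U_2(\Theta-U_1U_2)-f(P)$ as a telescoping sum. Each term contains a factor $U_i-P$ or $\Theta-1$, which we measure in $\|\cdot\|_1$. It also contains at least two factors among $U_1,U_2,P$, which we measure in $\|\cdot\|_{\sqrt\varpi}$. By Lemma~\ref{lemT}, both $\cG-\cG_0$ and its Lipschitz constant are $\tO(\eta^2)$ in $\|\cdot\|_{b\varpi}$.

Take $\rho$ of the form \eqref{expansion} and $\kappa=\kappa_*(1+\xi_0)$. We first solve
\[
\rho-\cG(\rho,\kappa)=(\eta\,\xi_{\Lambda_*}+\xi_1)\,\rho_*\cP_{l_*}.
\]
Since $\cL(\sigma_*\cP_{l_*})=\xi_{\Lambda_*}\rho_*\cP_{l_*}$, this is the problem of Proposition~\ref{linear}(ii), with $g$ depending on $(\sigma,\xi_0,\xi_1)$. On the ball of radius $\eta^{3/2}$, this $g$ has norm $\tO(\eta^2)$ and Lipschitz constant $\tO(\eta)$. The contraction principle gives a solution of size $\tO(\eta^2)$, continuous in $D\in J$. By Proposition~\ref{linear}(i), the number $\eta\,\xi_{\Lambda_*}+\xi_1$ changes sign on $J$, so it vanishes for some $D$.
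\end{proof}

\subsection{Reversal of the reaction behind the front}

We fix the solution of Proposition~\ref{nonradial}. The following estimate is the central step.

\begin{prop}\label{tail}
We have $\bar\rho(r)\le-\eta^7r^{-2}$ for all $r\ge7$.
\end{prop}

\begin{proof}
Let $Y=U_2-U_1$ and $H=1-U_1U_2$. Applying Lemma~\ref{lemT} to $\rho$ and to $\rho-\bar\rho$ gives
\begin{equation}\label{Ysize}
\|Y\|_1\lesssim\eta^2,\qquad \|Y-\bar Y\|_1\lesssim\eta^3 .
\end{equation}
In this proof, $\doteq$ denotes equality up to $\tO(\sqrt a\,r^{-2})$. This error is smaller than $\eta^kr^{-2}$ for every $k$. We have
\begin{equation}\label{eqs}
\rho\doteq KH,\qquad L_{d_i}U_i\doteq\rho/\e\quad(i=1,2),\qquad L_\e Y\doteq\e\eta^2\Delta U_2 .
\end{equation}
With $q=(U_1+U_2)K/\e$, the product rule gives
\begin{equation}\label{Heq}
(L_\e+q)H\doteq2\e\,\nabla U_1\cdot\nabla U_2-\e\eta^2U_1\Delta U_2 .
\end{equation}

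\smallskip\noindent\textbf{Step 1: the coefficients away from the front.}
The function $1-P_*$ is annihilated by $L_\e+\e^{-1}K_*P_*^3(1+P_*)$. By Lemma~\ref{lemE}(ii), $1-P_*$ and $r^2\rho_*$ are exponentially small for $r\ge3$. The same lemma, applied to \eqref{pinned2}, shows that $p_*$ and $r^2\sigma_*$ are exponentially small for $r\ge4$. By \eqref{flux}, so is $r^3\pp_rp_*$.

Comparing $w_*$ with $g_+$ on $r\ge4$ and using \eqref{logder}, we find $|w_*|_5\le e^{-c/\sqrt\e}\le\eta$. Together with \eqref{expansion} and \eqref{small}, this yields
\begin{equation}\label{coef}
\begin{aligned}
&U_1,U_2=1+\tO(\eta),\qquad q\asymp(\e r^2)^{-1}&&(r\ge3),\\
&K=K_*U_1^2U_2\,\big(1+\tO(\eta^2)\big)&&(r\ge5).
\end{aligned}
\end{equation}

\smallskip\noindent\textbf{Step 2: the pattern persists.}
We claim that $Z=\eta^{-3}Y_{l_*}$ satisfies
\begin{equation}\label{pattern}
|Z(r)|\ge c\e\qquad(r\ge6).
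\end{equation}
Here $\lambda=\e\Lambda_*\asymp1$. By \eqref{expansion} and Lemmas~\ref{lemT} and~\ref{lemE}(i), we have $[U_2-P_*-\eta p_*\cP_{l_*}]_{1/2}\lesssim\eta^2$. Since $\e\Delta=\frac12r\pp_r-L_\e$, the mode $l_*$ of \eqref{eqs} reads
\begin{equation}\label{Zeq}
L_{\e,\Lambda_*}(Z+p_*)=\tfrac12r\,\pp_rp_*+\tO(\eta r^{-2})\qquad(r>\tfrac12).
\end{equation}
Let $F$ solve
\[
\e F''+\Big(\frac r2-\frac{4\e}r\Big)F'=\frac{\lambda-6\e}{r^2}F,\qquad F(\tfrac14)=1,\quad F'(\tfrac14)=0 .
\]
A direct computation shows that $F/r$ is annihilated by the formal adjoint of $L_{\e,\Lambda_*}$ with respect to $\mathrm dr$. Variation of constants for $F'$ gives $0\le F'\le CF$. It then gives $1\le F\le C$ and $F'=2\lambda r^{-3}F+o(1)$, uniformly on $[\frac12,6]$.

Multiply \eqref{Zeq} by $F/r$ and integrate over $[\frac12,6]$. The function $p_*$ and its derivative are exponentially small at both ends. The same holds for $Z$ and $Z'$ at $r=\frac12$, by Lemma~\ref{lemT} and the equations for $U_1,U_2$. Also $\int_{1/2}^6|p_*|\dd r=O(\e)$, and $p_*\to\Phi'$ in the variable $z$. We obtain
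\begin{equation}\label{Z6}
\frac{F(6)}6\Big[(3+O(\e))Z(6)-\e Z'(6)\Big]=-\frac12\int_{1/2}^6F'p_*\dd r+\tO(\eta)=-\e\lambda F(1)(1+o(1)).
\end{equation}

For $r\ge6$, Step 1 and \eqref{Zeq} give $L_{\e,\Lambda_*}Z=\tO(\eta r^{-2})$. Hence $Z=Z(6)G+\tO(\eta)$ there, where $G$ is the bounded homogeneous solution with $G(6)=1$. This $G$ is positive and decreasing. By \eqref{flux}, $-G'\le3\lambda r^{-3}G$, so that $G\ge c$. Likewise, $|Z'(6)|\le C|Z(6)|+\tO(\eta)$. Now \eqref{Z6} implies \eqref{pattern}.

\smallskip\noindent\textbf{Step 3: the reaction is close to equilibrium.}
For $r\ge3$ we have $U_{1,2}=(1-H+Y^2/4)^{1/2}\mp Y/2$. By \eqref{Ysize}, $|U_i-\bar U_i|_R\lesssim|H|_R+\eta^3$ for $R\ge3$ and $i=1,2$. Lemma~\ref{lemE}(i) and \eqref{eqs} then give $[U_i]_R\lesssim|H|_R+\eta^3$. We insert this in \eqref{Heq} and apply Lemma~\ref{lemE}(ii):
\[
|H|_{R+1}\lesssim|H|_R^2+\eta^2|H|_R+\eta^5\qquad(R=3,4,5).
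\]
Starting from $|H|_3\lesssim\eta$, we find successively $|H|_4\lesssim\eta^2$, $|H|_5\lesssim\eta^4$ and $|H|_6\lesssim\eta^5$. Applying Lemma~\ref{lemE}(i) also to $H$ and to $\bar U_2$, we arrive at
\begin{equation}\label{orders}
|U_i-1|_6\lesssim\eta^2,\qquad [U_i]_6\lesssim\eta^3,\qquad |H|_6+[H]_6+[\bar U_2]_6\lesssim\eta^5 .
\end{equation}

\smallskip\noindent\textbf{Step 4: the sign.}
Let $r>6$. The identity $\nabla H=-(U_1+U_2)\nabla U_1-U_1\nabla Y$ and \eqref{orders} give $\nabla U_{1,2}=\mp\frac12\nabla Y+\tO(\eta^5/r)$. By \eqref{coef} and \eqref{orders}, up to errors $\tO(\eta^7r^{-2})$ we have
\[
\nabla U_1\cdot\nabla U_2=-\tfrac14|\nabla Y|^2,\qquad qH=\frac{2K_*}\e H,\qquad \eta^2U_1\Delta U_2=\eta^2\Delta U_2 .
\]
The spherical mean of the last term is $\eta^2\Delta\bar U_2=\tO(\eta^7r^{-2})$. By \eqref{pattern} and orthogonality, the spherical mean of $|\nabla Y|^2$ is at least $Y_{l_*}^2r^{-2}\ge c\e^2\eta^6r^{-2}$. Averaging \eqref{Heq} therefore gives
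\[
\Big(L_\e+\frac{2K_*}\e\Big)\bar H\le-c\,\e^3\eta^6r^{-2}\qquad(r>6).
\]
For small $c'>0$, the function $\bar H+2c'\e^4\eta^6$ is thus a subsolution. Lemma~\ref{lemE}(ii) yields $\bar H\le-c'\e^4\eta^6$ for $r\ge7$. Finally,
\[
\bar\rho=K_*\bar H+\tO(\eta^7r^{-2})\le-c\,\e^4\eta^6r^{-2}\le-\eta^7r^{-2}.\qedhere
\]
\end{proof}

\subsection{Positivity and choice of the rate constants}

We now complete the proof of Theorem~\ref{main}(i). Since $|\rho|\le C$, Proposition~\ref{tail} gives
\[
\langle\rho\rangle_{d_4}\le Cd_4^{-3/2}-c\,\eta^7d_4^{-1}=C\eta^{24}-c\,\eta^{23}.
\]
This comparison is where the dimension three is essential. By Lemma~\ref{lemS}, $M_4\le-\eta^{24}$, so that $\widehat M_4=M_4$. Also $M_3\asymp\e$. Define the positive constants
\[
C_3=\frac{M_3}{\e a},\qquad C_4=-\frac{3M_4}{\e a},\qquad
k^-=\frac{2\kappa}{\e\,C_3^{N+1}},\qquad k^+=\frac{2\kappa}{\e\,C_3^NC_4^3},
\]
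and put $U_i=C_i(1+as_i/M_i)$ for $i=3,4$. Then all four linear equations in \eqref{profile} hold. By \eqref{full}, the equation $\rho=\cG(\rho,\kappa)$ is exactly $\rho=\e b\cR(U)$. So $U$ is a bounded solution of \eqref{profile}. It is smooth by elliptic regularity, the origin being removable. The components $U_3,U_4$ lie between $C_i/2$ and $2C_i$.

It remains to show that $U_1$ and $U_2$ are positive. Both equal $\Phi+O(\e)$ uniformly. For fixed $z_0>0$ and small $\e$, they are thus bounded below by a positive constant on $\{z\ge-z_0\}$. In the ball $\{z<-z_0\}$ we have $\Theta-U_1U_2>0$, and hence
\[
(L_{d_2}+aE_{d_2})U_2=q_0U_2,\qquad 0\le q_0\le CU_1^2/\e .
\]
By \eqref{barrier} and \eqref{barrier2}, the function $(L_{d_2}+aE_{d_2})\widetilde B$ is at least $c\widetilde B/\e$ for $\frac12\le r\le1$, and at least $ca\widetilde B$ for $r\le\frac12$. We fix $z_0$ so large that $q_0\le c/(2\e)$ in the ball. For $r\le\frac12$, $q_0$ is exponentially small. Thus $\widetilde B$ is a positive strict supersolution of the equation for $U_2$, and the maximum principle gives $U_2>0$ in the ball. It follows that $\rho\ge0$ there, and then $U_1>0$. This proves Theorem~\ref{main}(i).

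\section{Blow-up in a bounded domain}\label{sec4}

We prove Theorem~\ref{main}(ii). The argument combines two known ideas: stability of a self-similar profile up to finitely many directions, as in \cite{CRS}, and inner-outer gluing, as in \cite{CPM}. All coefficients are now fixed, and constants may depend on them.

Let $x_0=0$, $Q=b^aU$, $\mathbf F(u)=(\beta-\alpha)\cR(u)$ and $\mathbf D=\operatorname{diag}(d_i)$. The matrix $\mathbf F'(Q(y))$ is bounded and tends to zero at infinity.

\smallskip\noindent\textbf{Step 1: the linearized flow.}
Let $X=C_0(\R^3)^4$. The operators $-(a+L_{d_i})$ generate a strongly continuous semigroup $\mathcal S_0(\tau)$ on $X$. It is a rescaled heat flow, and its norm is at most $e^{-a\tau}$. Let $\mathcal S(\tau)$ be the semigroup generated by $\mathcal A=-\operatorname{diag}(a+L_{d_i})+\mathbf F'(Q)$.

For $\tau>0$, the operator $\mathbf F'(Q)\mathcal S_0(\tau)$ is compact, by the Arzel\`a--Ascoli theorem. The integral of a strongly continuous family of compact operators is compact \cite[Theorem C.7]{EN}. By Duhamel's formula, $\mathcal S(1)-\mathcal S_0(1)$ is therefore compact. So the spectrum of $\mathcal S(1)$ outside the closed disc of radius $e^{-a}$ consists of isolated eigenvalues of finite multiplicity.

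Choose $\gamma\in(0,a)$ such that $\delta:=a-\gamma<1/(2N+12)$ and the circle of radius $e^{-\gamma}$ does not meet this spectrum. Let $\Pi$ be the spectral projection for the part outside the circle. It has finite rank, and for some $\gamma'>0$,
\[
\|\mathcal S(\tau)(I-\Pi)\|\le Ce^{-(\gamma+\gamma')\tau},\qquad \|\mathcal S(-\tau)\Pi\|\le Ce^{(\gamma-\gamma')\tau}\qquad(\tau\ge0).
\]
By density, there is a finite-dimensional space $X_0\subset C_c^\infty(\R^3)^4$ that $\Pi$ maps isomorphically onto $\Pi X$.

Put $\|g\|_\gamma=\sup_{\tau\ge\tau_0}e^{\gamma\tau}\|g(\tau)\|_X$. Given $g$, define $\psi_0\in X_0$ by $\Pi\psi_0=-\int_{\tau_0}^\infty\mathcal S(\tau_0-s)\Pi g\dd s$, and let
\begin{equation}\label{LP}
\psi(\tau)=\mathcal S(\tau-\tau_0)(I-\Pi)\psi_0+\int_{\tau_0}^\tau\mathcal S(\tau-s)(I-\Pi)g\dd s-\int_\tau^\infty\mathcal S(\tau-s)\Pi g\dd s .
\end{equation}
Then $\pp_\tau\psi=\mathcal A\psi+g$ in the mild sense, and $\psi(\tau_0)=\psi_0$. Moreover, $\|\psi\|_\gamma\le C\|g\|_\gamma$ with $C$ independent of $\tau_0$.

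\smallskip\noindent\textbf{Step 2: gluing.}
Let $\chi$ be a smooth cutoff, supported in a small ball in $\Omega$ and equal to $1$ near $0$. Put $\tau=-\ln(T-t)$, $\tau_0=-\ln T$ and $y=x/\sqrt{T-t}$. We seek
\[
u=\chi u^{\rm in}+u^{\rm out},\qquad u^{\rm in}=(T-t)^{-a}\big(Q(y)+\psi(y,\tau)\big).
\]
This $u$ solves \eqref{RD} provided that
\begin{align}
(\pp_t-\mathbf D\Delta)u^{\rm in}&=\mathbf F(u^{\rm in}+\chi u^{\rm out})&&\text{in }\R^3,\label{inner}\\
(\pp_t-\mathbf D\Delta)u^{\rm out}&=\mathbf F(\chi u^{\rm in}+u^{\rm out})-\chi\mathbf F(u^{\rm in}+\chi u^{\rm out})\notag\\
&\quad+\mathbf D\big(2\nabla\cdot(u^{\rm in}\nabla\chi)-u^{\rm in}\Delta\chi\big)&&\text{in }\Omega.\label{outer}
\end{align}
We impose the boundary condition on $u^{\rm out}$, and we set $u^{\rm out}(\cdot,0)=(1,1,1,1)$. Consider continuous pairs with $\|\psi\|_\gamma\le1$ and $\sup|u_i^{\rm out}|\le2$.

Equation \eqref{inner} is $\pp_\tau\psi=\mathcal A\psi+g$, with
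\[
g=\mathbf F(Q+\psi+e^{-a\tau}\chi u^{\rm out})-\mathbf F(Q)-\mathbf F'(Q)\psi .
\]
Both $\|g\|_\gamma$ and the corresponding Lipschitz constant are $O(T^\gamma+T^\delta)$.

The right-hand side of \eqref{outer} vanishes near $0$. Away from $0$ we have $|u^{\rm in}|\le C(T-t)^{-\delta}$. Since $(N+6)\delta<\frac12$, the terms not in divergence form are $O((T-t)^{-1/2})$. For the remaining term we use the heat kernel bound $\|e^{t\Delta}\nabla\cdot G\|_\infty\le Ct^{-1/2}\|G\|_\infty$, valid for bounded times and fields $G$ supported in $\operatorname{supp}\chi$. Thus the Duhamel integral for \eqref{outer} is $O(T^{1/2-\delta})$ in the supremum norm, and so is its Lipschitz constant.

For small $T$, formula \eqref{LP} and Duhamel's formula for \eqref{outer} therefore define a contraction. Its fixed point gives a mild solution $u$ that is bounded on each interval $[0,T']$ with $T'<T$, and hence is classical.

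\smallskip\noindent\textbf{Step 3: conclusion.}
The function $\psi(\tau_0)$ belongs to $X_0$ and has norm at most $T^\gamma$. It is smooth and supported in a fixed compact set, so $Q+\psi(\tau_0)>0$ for small $T$. Thus the initial data are smooth, at least $1$, and constant outside $\operatorname{supp}\chi$. The solution remains positive by the maximum principle. The asserted limit follows from $\|\psi(\tau)\|_X\le e^{-\gamma\tau}$ and the boundedness of $u^{\rm out}$.

Finally, let $\tilde\chi$ be a cutoff that vanishes near $0$ and equals $1$ outside a small ball. On its support, $|u|\le C(T-t)^{-\delta}$. The Duhamel estimate of Step 2, applied to $\tilde\chi u$, shows that $\tilde\chi u$ is bounded up to time $T$. The proof of Theorem~\ref{main} is complete.

\section{Concluding remarks}\label{sec5}

We have constructed finite-time singularities for a single reversible mass-action reaction with constant coefficients. Up to the blow-up time, the solutions in Theorem~\ref{main}(ii) conserve $\sum_i\int_\Omega u_i\dd x$ and satisfy \eqref{ED}. By adding dummy variables, one obtains blow-up in the whole space and on the torus in every dimension $n\ge3$. Renormalized solutions coincide with a smooth positive solution as long as it exists \cite{F17}. Every renormalized solution with our initial data is therefore unbounded as well.

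The convergence theorem of \cite{LWWW} is not affected, since $A+B\rightleftharpoons C$ is quadratic. For general reactions, however, its regularity hypothesis cannot be deduced from detailed balance and smooth positive data. Maximum norm error estimates of that type can hold only before the first singular time.

Our example has a large order, which we have not tried to make explicit. It also has widely separated diffusion coefficients and species that occur on both sides of the reaction. The construction does not settle dimensions one and two, nor reactions whose two sides have no species in common.

\end{document}
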